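\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\tw}{\operatorname{tw}}

\begin{document}
\title[Optimal growth of similarity constants]{Similarity to contraction semigroups:\\ the optimal growth of similarity constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oliva-Maza and Tomilov proved that a Hilbert space $C_0$-semigroup $(T(t))_{t\ge0}$ is similar to a contraction semigroup if $(e^{-\lambda t}T(t))_{t\ge0}$ is, and if a single operator $T(\tau)$ is similar to a contraction. After rescaling time, their bound for the similarity constant grows like $\sqrt{\lambda\tau}$. We show that the true growth is
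\[
M^2\log(\lambda\tau)\exp\big(-\Theta(M^{-2}\log^*(\lambda\tau))\big),
\]
where $M=\sup_{t\le\tau}\|T(t)\|\ge2$ and $\log^*$ is the iterated logarithm. We also find the optimal dependence on the two given similarity constants. The same growth governs polynomials of power bounded operators. Thus Peller's logarithmic estimate can be improved for each fixed power bound, but not by any fixed iterate of the logarithm.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{State of the art and motivation}
For a bounded operator $T$ on a complex Hilbert space, let $C(T)\in[1,\infty]$ be the infimum of $\|R\|\|R^{-1}\|$ over invertible $R$ with $\|RTR^{-1}\|\le1$. For a $C_0$-semigroup $\cT=(T(t))_{t\ge0}$ define $\cC(\cT)$ in the same way, with one $R$ serving all $t$. Write $e_{-\lambda}\cT=(e^{-\lambda t}T(t))_{t\ge0}$.

The main result of Oliva-Maza and Tomilov \cite[Theorems 1.4 and 5.1]{OT} splits the similarity problem for $\cT$ into a problem for small times and a problem for large times. It says that for $\lambda,\tau>0$ and $M=\sup_{t\le\tau}\|T(t)\|$,
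\[
\cC(\cT)\le\sqrt2\,\cC(e_{-\lambda}\cT)\frac{e^{2\lambda}-1}{2\lambda}
+2\sqrt2\,C(T(\tau))M^2\max\{1,\sqrt\tau\}.
\]
Since $\cC(\cT)$ does not depend on the unit of time, one may normalize $\lambda=1$, which gives
\begin{equation}\label{old}
\cC(\cT)\lesssim\cC(e_{-\lambda}\cT)+M^2C(T(\tau))\sqrt{1+\lambda\tau}.
\end{equation}
Here and below, $\lesssim$ means an inequality up to an absolute constant. No optimality is claimed in \cite{OT}, and our purpose is to find the optimal form of \eqref{old}.

The two hypotheses control the times below $1/\lambda$ and above $\tau$. In between, only the bound $M$ is available. The classical tool in that situation is Peller's estimate \cite{Pe}: if $\sup_n\|T^n\|\le M$ and $f$ is a polynomial of degree $N\ge2$, then
\begin{equation}\label{peller}
\|f(T)\|\lesssim M^2\log N\,\|f\|_\infty .
\end{equation}
Semigroup versions are due to Haase \cite{Ha} and to Haase and Rozendaal \cite{HR}. In the other direction, Schwenninger \cite{S1,S2} used conditional bases to obtain growth $(\log N)^\gamma$ for each $\gamma<1$, with an operator depending on $\gamma$. To our knowledge, the right order in \eqref{peller} was not known. Peller's argument would already put a logarithm in place of the square root in \eqref{old}. It turns out that the logarithm is not the final answer either.

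\subsection{Ideas and results}
All logarithms are to base $2$. Put $\tw(0)=1$, $\tw(k+1)=2^{\tw(k)}$, and let $\log^*x$ be the least $k\ge0$ with $x\le\tw(k)$. For $c>0$ set
\[
G_c(M,x)=M^2\log(2+x)\exp\Big(-c\,\frac{\log^*x}{M^2}\Big).
\]

\begin{theorem}\label{main}
There is an absolute constant $c_1>0$ with the following property. If $\cT$ is a $C_0$-semigroup on a Hilbert space, $\lambda,\tau>0$, and $\|T(t)\|\le M$ for $0\le t\le\tau$, then
\[
\cC(\cT)\lesssim\cC(e_{-\lambda}\cT)+M^2C(T(\tau))+G_{c_1}(M,\lambda\tau).
\]
\end{theorem}

In particular, the dependence on $\lambda\tau$ no longer multiplies $C(T(\tau))$. Each of the three terms is needed.

\begin{theorem}\label{sharp}
There is an absolute constant $c_2$ with the following property. Let $M\ge2$, $K,K'\ge1$, and let $\lambda,\tau>0$ satisfy $\lambda\tau\ge M^{c_2}$. Then there is a Hilbert space $C_0$-semigroup $\cT$ with
\[
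\cC(e_{-\lambda}\cT)\le K,\qquad C(T(\tau))\le K',\qquad\sup_{t\le\tau}\|T(t)\|\le M,
\]
and
\[
\cC(\cT)\gtrsim K+M^2K'+G_{32}(M,\lambda\tau).
\]
\end{theorem}

If $M^2\ge\log^*(\lambda\tau)$, the two bounds agree up to an absolute factor. In general they differ, beyond such a factor, only in the numerical constant in the exponent. Both theorems rest on the following two-sided form of \eqref{peller}.

\begin{theorem}\label{poly}
There are absolute constants $c_1,c_3>0$ such that the following holds.
\begin{enumerate}
\item[(i)] If $T$ acts on a Hilbert space and $\sup_n\|T^n\|\le M$, then
$\|f(T)\|\lesssim G_{c_1}(M,N)\|f\|_\infty$
for all analytic polynomials $f$ of degree at most $N$, with scalar or matrix coefficients.
\item[(ii)] Let $M>1$ and let $N\ge\max\{M,2\}^{c_3}$ be an integer. There are a matrix $T$ with $T^N=0$ and $\sup_n\|T^n\|\le M$, and a scalar analytic polynomial $f$ of degree less than $N$ with $\|f\|_\infty\le1$, such that
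\[
\|f(T)\|\gtrsim
\begin{cases}G_{32}(M,N),&M\ge2,\\
\big(\frac{M-1}3\big)^{4\log^*N+10}\log N,&1<M<2.\end{cases}
\]
\end{enumerate}
\end{theorem}

So for every fixed $M>1$ the extremal growth is $o(\log N)$, but it eventually exceeds $\log N/\log\cdots\log N$ for any fixed number, at least two, of logarithms in the denominator.

The function $\log^*$ appears for the following reason. Estimate \eqref{peller} adds up the contributions of $\log N$ dyadic blocks of frequencies. Average these contributions over $R$ consecutive blocks. We show that averages whose lengths $R$ are separated by a few exponentiations live on essentially disjoint parts of the circle. An orbit bounded by $M$ has room for only about $M^2$ such parts of unit size. Hence every $O(M^2)$ exponentiations gain a factor $2$. This is proved in Section \ref{upper}, and Theorem \ref{main} is deduced in Section \ref{together}. In Section \ref{lower} we realize this nested structure in a triangular operator of the type introduced by Foguel \cite{Fo}. The choice of weights there was guided by Pisier's shift-boundedness condition for coefficients of power bounded operators \cite{Pi}.

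\section{Preliminaries: notation and tools}

Integrals over tori are taken with respect to normalized Haar measure. Unless stated otherwise, a \emph{polynomial} is a trigonometric polynomial $f=\sum\hat f(n)z^n$ with coefficients in $M_d(\CC)$, where $d$ is arbitrary. Its \emph{frequencies} are the $n$ with $\hat f(n)\ne0$, and $\deg f$ is the largest modulus of a frequency. We put $f^*(z)=f(z)^*$ and $\|f\|_\infty=\max_\TT\|f(z)\|$. If $f$ is analytic and $T$ acts on $H$, then $f(T)=\sum\hat f(n)\otimes T^n$ acts on $\CC^d\otimes H$. We write $T$ also for $I\otimes T$.

We use three classical results.
\begin{itemize}
\item \emph{Paulsen's theorem} \cite[Chapter 9]{Pa}: $C(T)$ is the supremum of $\|f(T)\|$ over all $d$ and all analytic polynomials $f$ with $\|f\|_\infty\le1$.
\item \emph{The Nehari--Page theorem} \cite{Pg}: the distance in $L^\infty(\TT;M_d)$ from $P$ to $z^nH^\infty(M_d)$ is attained, and equals $\sup|\int\langle P\xi,\eta\rangle|$. The supremum is over unit vectors $\xi,\eta\in L^2(\TT;\CC^d)$ such that the frequencies of $\xi$ are non-negative and those of $\eta$ are less than $n$.
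\item \emph{The Rudin--Shapiro signs} \cite{Ru}: if $n$ is a power of $2$, there are $\varepsilon_j=\pm1$ with $|\sum_{j=0}^{n-1}\varepsilon_jz^j|\le\sqrt{2n}$ on $\TT$.
\end{itemize}

Let $\Phi_n=n^{-1}|1+z+\dots+z^{n-1}|^2$ be the Fej\'er kernel, so that $\hat\Phi_n(l)=(1-|l|/n)_+$. For $k\ge0$ let $V_k$ be convolution with $2\Phi_{2^{k+1}}-\Phi_{2^k}$. It has norm at most $3$ on $L^\infty$. Its symbol is even, takes values in $[0,1]$, is non-decreasing in $k$, equals $1$ for $|l|\le2^k$, and vanishes for $|l|\ge2^{k+1}$. For an analytic polynomial $f$ put
\[
f_{m,R}=(V_{m+R}-V_m)f .
\]
The frequencies of $f_{m,R}$ lie in $(2^m,2^{m+R+1})$, and $\|f_{m,R}\|_\infty\le6\|f\|_\infty$.

Fix $M\ge1$. For $L\ge1$ let $\kappa(L)$ be the supremum of $\|f(T)\|$ over all Hilbert space operators with $\sup_n\|T^n\|\le M$, and all polynomials with $\|f\|_\infty\le1$ whose frequencies lie in $[n,2^Ln]$ for some integer $n\ge1$. We recall Peller's argument \cite{Pe} in the form that we need.

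\begin{lemma}\label{basic}
One has $\kappa(L)\lesssim M^2L$.
\end{lemma}
\begin{proof}
A polynomial as above is the sum of $O(L)$ of the pieces $V_0f$ and $f_{m,1}$. So we may assume that its frequencies lie in $[n,4n]$. For unit vectors $x,y$ put $X=\sum_{j=0}^{4n}z^{-j}T^jx$ and $Y=\sum_{i=0}^{n-1}z^iT^{*i}y$. Then
\[
n|\langle f(T)x,y\rangle|=\Big|\int\langle fX,Y\rangle\Big|\le\|f\|_\infty M^2\sqrt{n(4n+1)}.\qedhere
\]
\end{proof}

\section{Intermediate times: going below the logarithm}\label{upper}

This section is devoted to the following improvement of Lemma \ref{basic}.

\begin{theorem}\label{kappa}
There is an absolute constant $c_1>0$ such that
\[
\kappa(L)\lesssim M^2L\exp(-c_1M^{-2}\log^*L),\qquad L\ge1.
\]
\end{theorem}

\subsection{Cut-off polynomials}
Fix an analytic polynomial $f$ with $\|f\|_\infty\le1$ and an integer $r\ge4$. We first construct polynomials of low degree which are close to the identity wherever $f_{m,r}$ is not small.

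\begin{lemma}\label{cut}
For each $m\ge5r$ there is a polynomial $q_m=q_{m,r}$ with $0\le q_m\le I$ and $\deg q_m\le2^{m-r}$ such that:
\begin{enumerate}
\item[(i)] $\|(I-q_m)f_{m,r}\|_\infty\lesssim2^{-r}$;
\item[(ii)] if $k\ge5r$ and $\xi$ is a $\CC^d$-valued polynomial of degree at most $2^k$, then
$\sum_{m>k}\|q_m\xi\|_2^2\lesssim2^{10r}\|\xi\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h=f_{m,r}$, $n=2^{m-5r}$, $\nu=2^{4r}$, and $W=\frac1{36}\Phi_n*(hh^*)$. Then $0\le W\le I$ and $\deg W<n$. Let $\wp$ be the algebraic polynomial of degree $\nu-1$ defined by
\[
\wp(\sin^2\theta)=\Big(\frac{\sin\nu\theta}{\nu\sin\theta}\Big)^2=\frac1\nu\sum_{|l|<\nu}\Big(1-\frac{|l|}\nu\Big)\cos2l\theta .
\]
For $x\in[0,1]$ we have $0\le\wp(x)\le1$, $x\wp(x)\le\nu^{-2}$ and $1-\wp(x)\le2\nu^2x$. Set $q_m=I-\wp(W)$.

Fix $z_0\in\TT$ and $w\in\CC^d$. The polynomial $\sum_{j=0}^{n-1}(z\bar z_0)^j\,h^*(z)w$ has at most $2^{m+r+1}+n$ frequencies. By the Cauchy--Schwarz inequality and Parseval's identity,
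\[
n^2\|h^*(z_0)w\|^2\le(2^{m+r+1}+n)\,n\,(\Phi_n*\|h^*w\|^2)(z_0).
\]
Thus $hh^*\lesssim2^{6r}W$ pointwise, and $\|\wp(W)h\|_\infty^2\lesssim2^{6r}\nu^{-2}=2^{-2r}$. This is (i).

To prove (ii), let $\|\xi\|_2=1$ and $\xi_\omega(z)=\xi(\omega z)$. For every $n'\ge1$,
\begin{equation}\label{rot}
\int\Phi_{n'}(\omega)\|\xi_\omega-\xi\|_2^2\,d\omega
=2\sum_l\min\{1,|l|/n'\}\|\hat\xi(l)\|^2\le2\min\{1,2^k/n'\}.
\end{equation}
Since $q_m^2\le q_m\le2\nu^2W$, it follows that
\[
\nu^{-2}\|q_m\xi\|_2^2\lesssim\int\Phi_n(\omega)\|h^*\xi_\omega\|_2^2\,d\omega
\lesssim\|h^*\xi\|_2^2+\min\{1,2^{k-m+5r}\}.
\]
The kernel of $V_j$ is dominated by $2\Phi_{2^{j+1}}+\Phi_{2^j}$. So \eqref{rot} and $\|f\|_\infty\le1$ also give
$\|(V_jf^*)\xi-V_j(f^*\xi)\|_2\lesssim2^{(k-j)/2}$. Hence
\[
\|h^*\xi\|_2^2\lesssim\|(V_{m+r}-V_m)(f^*\xi)\|_2^2+2^{k-m}.
\]
The symbols of $V_{m+r}-V_m$ take values in $[0,1]$, and their sum over $m$ is at most $r$. Therefore $\sum_{m>k}\|q_m\xi\|_2^2\lesssim\nu^2r\le2^{10r}$.
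\end{proof}

Long averages of bounded multiples of the cut-offs are uniformly close to analytic polynomials with high frequencies only. The proof is related to the dual form of Paley's inequality; cf.\ \cite{HP}.

\begin{lemma}\label{analytic}
Let $s\ge1$ and $\mu$ be integers, $S=s^2$, and $\mu-S\ge5r$. For $\mu-S<m\le\mu$ let $b_m$ be polynomials with $\|b_m\|_\infty\le1$ and $\deg(b_mq_m)\le2^{m-3}$. Then
\[
P:=\frac1S\sum_{\mu-S<m\le\mu}b_mq_m=g+g',
\]
where the frequencies of $g$ lie in $[2^{\mu-S},2^{\mu-2}]$, $\deg g'\le2^{\mu-2}$, and $\|g'\|_\infty\lesssim2^{5r}s^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\xi,\eta$ be as in the Nehari--Page theorem with $n=2^{\mu-S}$. Denote by $\xi^{(m)}$ the part of $\xi$ with frequencies at most $2^m$. The remaining frequencies do not contribute to $\int\langle b_mq_m\xi,\eta\rangle$, so this integral is at most $\|q_m\xi^{(m)}\|_2$ in modulus.

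Split $(\mu-S,\mu]$ into $s$ intervals $(k,k+s]$. For $m\in(k,k+s]$,
\[
\|q_m\xi^{(m)}\|_2\le\|q_m\xi^{(k)}\|_2+\|\xi^{(k+s)}-\xi^{(k)}\|_2 .
\]
By Lemma \ref{cut}(ii), the mean of the first term over $(k,k+s]$ is $\lesssim2^{5r}s^{-1/2}$. By orthogonality, the mean of the second term over the $s$ intervals is at most $s^{-1/2}$. Thus $P=g_0+g_0'$ with $g_0\in z^nH^\infty(M_d)$ and $\|g_0'\|_\infty\lesssim2^{5r}s^{-1/2}$. Now apply $V_{\mu-3}$, which fixes $P$.
\end{proof}

\subsection{The iteration}
Put $\theta_k=\sup\{\kappa(L)/(M^2L):L\ge\tw(k)\}$. By Lemma \ref{basic}, $\theta_k\lesssim1$.

\begin{proposition}\label{step}
For all integers $k\ge3$ and $J\ge1$,
\[
\theta_{k+3J}\lesssim MJ^{-1/2}\theta_k+M^2J^{-1}2^{-\tw(k)}.
\]
\end{proposition}
\begin{proof}
Let $L\ge\tw(k+3J)$, and let $T,f,n$ be as in the definition of $\kappa(L)$. Fix unit vectors $x,y\in\CC^d\otimes H$ and write $\Lambda(g)=\langle g(T)x,y\rangle$.

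The operator $(h_1,\dots,h_p)\mapsto(Th_p,h_1,\dots,h_{p-1})$ has powers bounded by $M$, and its $p$-th power is $T\oplus\dots\oplus T$. Passing to this operator and to $f(z^p)$, we may assume that $n\ge2^{20L}$. All shifts and window lengths used below are at most $L$. So sums over $m$ or $\mu$ may be taken over the integers $\ge10L$, and only the $O(L)$ indices within $5L$ of $\log n$ contribute.

By Lemma \ref{basic},
\begin{equation}\label{crude}
|\Lambda(bf_{m,R})|\lesssim M^2R\,\|bf_{m,R}\|_\infty\qquad\text{if }\deg b\le2^{m-1}.
\end{equation}

\smallskip
\emph{Step 1: choice of lengths.}
Put $u_{m,R}=R^{-1}f_{m,R}(T)x$ and $\mathcal E(R)=\sum_m\|u_{m,R}\|^2$. Then $\mathcal E(1)\lesssim M^4L$. Since $u_{m-R,2R}=\frac12(u_{m-R,R}+u_{m,R})$, the parallelogram law gives
\[
\mathcal E(R)-\mathcal E(2R)=\tfrac14\sum_m\|u_{m,R}-u_{m-R,R}\|^2 .
\]
Let $R_1=\tw(k)$. Given $R_{j-1}$, where $2\le j\le J$, put $Q_j=2^{50R_{j-1}}$. By the pigeonhole principle and the Cauchy--Schwarz inequality, there is a power of two $R_j\in[2^{Q_j},4^{Q_j}]$ with
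\begin{equation}\label{stable}
\sum_m\|u_{m,R_j}-u_{m-R_j,R_j}\|\lesssim M^2L\,Q_j^{-1/2}.
\end{equation}
As $R_1\ge16$, we have $R_j\le\tw(k+3j-3)\le L$.

\smallskip
\emph{Step 2: a partition of the identity.}
With the cut-offs of Lemma \ref{cut}, set
\[
E_{m,0}=I,\qquad E_{m,j}=E_{m,j-1}(I-q_{m,R_j}),\qquad p_{m,j}=E_{m,j-1}q_{m,R_j}.
\]
These polynomials have norm at most $1$ and degree at most $2^{m-3}$, and
$I=p_{m,1}+\dots+p_{m,j}+E_{m,j}$. Since $q^2\le I-(I-q)^2$ for $0\le q\le I$,
\begin{equation}\label{row}
\sum_{j=1}^Jp_{m,j}p_{m,j}^*\le\sum_{j=1}^J(E_{m,j-1}E_{m,j-1}^*-E_{m,j}E_{m,j}^*)\le I.
\end{equation}
Moreover $\sum_mf_{m,R}=Rf$, and so
\begin{equation}\label{split}
J\Lambda(f)=\sum_{j=1}^J\frac1{R_j}\sum_m\Big(\Lambda(p_{m,j}f_{m,R_j})+\Lambda(E_{m,j}f_{m,R_j})+\sum_{i<j}\Lambda(p_{m,i}f_{m,R_j})\Big).
\end{equation}
By Lemma \ref{cut}(i) and \eqref{crude}, the middle terms contribute $\lesssim M^2L\sum_j2^{-R_j}\lesssim M^2L2^{-R_1}$.

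\smallskip
\emph{Step 3: the diagonal terms.}
Fix $m$ and let $2^{m-3}\le l<2^{m-2}$. The frequencies of $z^lp_{m,j}$ lie in $[0,2^{m-1}]$, and those of $z^{-l}f_{m,R_j}$ lie in $[2^{m-1},2^{m+R_j+1}]$. Hence, with $y_{l,j}=(z^lp_{m,j})(T)^*y$,
\[
|\Lambda(p_{m,j}f_{m,R_j})|\le6\kappa(R_j+2)\|y_{l,j}\|\lesssim M^2\theta_kR_j\|y_{l,j}\| .
\]
The vector $y_{l,j}$ is the $l$-th Fourier coefficient of $p_{m,j}^*Y$, where $Y=\sum_{i=0}^{2^{m-1}}z^iT^{*i}y$. By \eqref{row},
\[
\sum_l\sum_j\|y_{l,j}\|^2\le\|Y\|_2^2\le(2^{m-1}+1)M^2 .
\]
So $\sum_j\|y_{l,j}\|^2\le5M^2$ for some $l$. The diagonal terms therefore contribute $\lesssim M^3\sqrt J\,\theta_kL$ to \eqref{split}.

\smallskip
\emph{Step 4: the terms with $i<j$.}
Write $R=R_j$, $r=R_{j-1}$, $p_m=p_{m,i}$, $s=2^{12r}$ and $S=s^2$. We claim that
\begin{equation}\label{off}
\frac1R\sum_m|\Lambda(p_mf_{m,R})|\lesssim M^4L2^{-r}.
\end{equation}
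Choose $\omega_m\in\TT$ with $\omega_m\Lambda(p_mf_{m,R})\ge0$, and put $P_\mu=S^{-1}\sum_{\mu-S<m\le\mu}\omega_mp_m$. For $\mu-S<m\le\mu$ we have
$f_{m,R}-f_{\mu,R}=f_{m,\mu-m}-f_{m+R,\mu-m}$. So \eqref{crude} yields
\[
\frac1R\sum_m|\Lambda(p_mf_{m,R})|\le\frac1R\sum_\mu|\Lambda(P_\mu f_{\mu,R})|+O(M^2LS/R).
\]
Apply Lemma \ref{analytic} with $R_i\le r$ in the role of $r$ and with $b_m=\omega_mE_{m,i-1}$. We get $P_\mu=g+g'$ with $\|g'\|_\infty\lesssim2^{-r}$, and hence $\|g\|_\infty\lesssim1$. By \eqref{crude},
$R^{-1}|\Lambda(g'f_{\mu,R})|\lesssim M^22^{-r}$.

The frequencies of both $g$ and $gf_{\mu-R,R}$ lie in $[2^{\mu-S},2^{\mu+2}]$. By Lemma \ref{basic},
\begin{align*}
R^{-1}|\Lambda(gf_{\mu,R})|&\le\|g(T)\|\,\|u_{\mu,R}-u_{\mu-R,R}\|+R^{-1}\|(gf_{\mu-R,R})(T)\|\\
&\lesssim M^2S\|u_{\mu,R}-u_{\mu-R,R}\|+M^2S/R .
\end{align*}
Sum over $\mu$ and use \eqref{stable}. Since $SQ_j^{-1/2}=2^{-r}$ and $S/R\le2^{-r}$, we obtain \eqref{off}.

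\smallskip
Finally, $\sum_{j\ge2}(j-1)2^{-R_{j-1}}\lesssim2^{-R_1}$. So \eqref{split} gives
$J|\Lambda(f)|\lesssim M^3\sqrt J\,\theta_kL+M^4L2^{-R_1}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kappa} and of Theorem \ref{poly}(i)]
Take $J=\lceil cM^2\rceil$ with a large absolute constant $c$. Then Proposition \ref{step} gives $\theta_{k+3J}\le\theta_k/4+2^{-\tw(k)}$, and by induction $\theta_{3+3Ji}\lesssim2^{-i}$. If $\log^*L\ge4$, use this with $i=\lfloor(\log^*L-4)/(3J)\rfloor$. Otherwise use Lemma \ref{basic}. This proves Theorem \ref{kappa}.

We may assume $c_1\le1/2$, so that $G_{c_1}\gtrsim1$. Since $\log^*\log(4+x)\ge\log^*x-1$,
\begin{equation}\label{kG}
\kappa(\log(4+x))\lesssim G_{c_1}(M,x),\qquad x\ge0.
\end{equation}
Theorem \ref{poly}(i) follows by applying \eqref{kG} to $f-\hat f(0)$.
\end{proof}

\section{Small, intermediate and large times together}\label{together}

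We discretize $\cT$ and split a test polynomial into three parts. The averaged norm used for the third part, and the passage to the limit, are adapted from \cite[Theorem 4.9 and Proposition 6.1]{OT}.

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $K=\cC(e_{-\lambda}\cT)$ and $K'=C(T(\tau))$ are finite. Let $N=2^b\ge\max\{4,\lambda\tau\}$ and $T=T(\tau/N)$. Let $a\ge0$ be the largest integer with $2^a\le N/\max\{4,\lambda\tau\}$. Given an analytic polynomial $f$ with $\|f\|_\infty\le1$, write
\[
f=f'+f''+f''',\qquad f'=V_af,\quad f''=(V_{b-2}-V_a)f,\quad f'''=f-V_{b-2}f .
\]

Put $\varrho=e^{-\lambda\tau/N}$, so that $C(\varrho T)\le K$. Since $\deg f'\le2N/(\lambda\tau)$, the maximum principle gives $\|f'(\cdot/\varrho)\|_\infty\le3e^2$. Hence $\|f'(T)\|\le3e^2K$.

The frequencies of $f''$ lie in $[2^a,N/2]$, and $N/2^{a+1}\le4+\lambda\tau$. Let $S$ be the nilpotent right shift on $\ell^2(\{0,\dots,N\})$. All powers of $T\otimes S$ are bounded by $M$. If $\xi$ and $\eta$ are the indicators of $[0,N]$ and $[N/2,N]$, then $\langle S^n\xi,\eta\rangle=\|\eta\|^2$ for $n\le N/2$. Thus, by \eqref{kG},
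\[
\|f''(T)\|\le\sqrt2\,\|f''(T\otimes S)\|\lesssim G_{c_1}(M,\lambda\tau).
\]

Next, $f'''=z^{N/4}g$ with $g$ analytic and $\|g\|_\infty\le4$. Choose a Hilbertian norm with $\|h\|\le\|h\|_{\rm eq}\le2K'\|h\|$ in which $T^N$ is a contraction. Then $T$ is a contraction for the equivalent norm $\|h\|_\circ^2=N^{-1}\sum_{n=0}^{N-1}\|T^nh\|_{\rm eq}^2$. We have $\|h\|_\circ\le2MK'\|h\|$ and
\[
\|T^{N/4}h\|^2\le\frac{4M^2}N\sum_{n<N/4}\|T^nh\|^2\le4M^2\|h\|_\circ^2 .
\]
These inequalities persist on $\CC^d\otimes H$. Von Neumann's inequality for $g(T)$ in the norm $\|\cdot\|_\circ$ gives $\|f'''(T)\|\le16M^2K'$.

By Paulsen's theorem, $C(T(\tau/N))<B$ for some $B\lesssim K+M^2K'+G_{c_1}(M,\lambda\tau)$ independent of $N$. So there are operators $I\le X_N\le B^2I$ with $T(\tau/N)^*X_NT(\tau/N)\le X_N$. Let $X$ be a weak cluster point of $X_N$ as $b\to\infty$. Then $T(t)^*XT(t)\le X$ for all dyadic rational multiples $t$ of $\tau$, and by strong continuity for all $t\ge0$. Hence $\cC(\cT)\le B$.
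\end{proof}

\section{Optimality: Foguel type examples}\label{lower}

In this section $M>1$, and we put
\[
\beta=(M-1)/2,\qquad\delta=\beta^{-2}.
\]
Our main task is to prove the next statement.

\begin{proposition}\label{example}
For every $\ell\ge1$ there are an integer $N$ with $\log N\lesssim\ell+\log(2M)$, a matrix $T$ with $T^N=0$ and $\sup_n\|T^n\|\le M$, and a scalar analytic polynomial $f$ with $\deg f<N$ and $\|f\|_\infty\le1$, such that
\[
\|f(T)\|\gtrsim(1+\delta^{-1})(1+\delta)^{-2\log^*\ell-5}\,\ell .
\]
\end{proposition}

The matrix $T$ will be a weighted shift built from a bounded evolution family. Its time variable is written in a mixed radix, with one digit for each vertex of a tree. All functions in this section are scalar.

\subsection{Digits and the tree}
\begin{lemma}\label{digit}
Let $n\ge4$ be a power of two and $b=n^{18}$. There are $\psi\in L^\infty(\TT)$ and polynomials $\chi,q$ of degree less than $b$ such that:
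\begin{enumerate}
\item[(i)] $\int|\psi|=1$ and $\sup_l|\hat\psi(l)|\le1/n$;
\item[(ii)] $|\chi|\le q\le1$, $\int q=n^{-2}$, and all frequencies of $\chi$ are positive;
\item[(iii)] $\sum_l(1-|l|/b)\hat\chi(l)\hat\psi(l)\ge(1-1/n)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide an arc of measure $n^{-2}$ into $n^4$ equal arcs. Let $g$ take the Rudin--Shapiro signs on these arcs and vanish elsewhere. Then
$|\hat g(l)|\le\sqrt2\,n^2\min\{n^{-6},(\pi|l|)^{-1}\}$. With $m=n^{16}$ set
\[
\psi(z)=n^2z^mg(\bar z),\qquad\chi=z^m(\Phi_m*g),\qquad q=\Phi_m*|g| .
\]
Properties (i) and (ii) are immediate. Further,
\[
\hat\chi(m+l)\hat\psi(m+l)=n^2(1-|l|/m)_+|\hat g(l)|^2,\qquad n^2\sum_l|\hat g(l)|^2=1,
\]
and $n^2\sum_l(|l|/m)^{1/2}|\hat g(l)|^2\le2n^6m^{-1/2}\le1/n$. As $2m/b\le1/n$, (iii) follows.
\end{proof}

Let $n_j=\tw(j+2)$ and $\ell_j=n_0\cdots n_{j-1}$, with $\ell_0=1$. Choose $j_0$ with $\ell_{j_0}\le\ell<\ell_{j_0+1}$. Consider the following rooted ordered tree. The root has $\lfloor\ell/\ell_{j_0}\rfloor$ children, which have height $j_0$. Any other vertex of height $j\ge1$ has $n_{j-1}$ children of height $j-1$. The vertices of height $0$ are the leaves. There are between $\ell/2$ and $\ell$ leaves, and each path from the root to a leaf has
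\[
J=j_0+2\le\log^*\ell+2
\]
vertices.

Put $n(u)=n_j$ for a non-root vertex $u$ of height $j$. For the root, let $n(u)$ be the power of two in $[4M,8M)$. To each vertex $u$ attach a variable $\zeta_u\in\TT$, and let $b_u$ and $\psi_u,\chi_u,q_u$ (functions of $\zeta_u$) be given by Lemma \ref{digit} with $n=n(u)$. Set $N=\prod_u2b_u$. There are at most $\ell/\ell_j$ non-root vertices of height $j$, and $(\log n_j)/\ell_j=1/\ell_{j-1}$ for $j\ge1$. Therefore
\begin{equation}\label{size}
\log N\lesssim\log(2M)+\ell .
\end{equation}

Order the vertices depth-first: a vertex precedes its descendants, and its whole subtree precedes its younger siblings. For a vertex $v$ let $v_1,\dots,v_d=v$ be the path from the root, where $d=d(v)$ is the depth. Every $u$ with $v_h<u\le v$ is a descendant of $v_h$. Put
\[
\Psi_v=\psi_{v_1}\cdots\psi_{v_d},\qquad\|p\|_v^2=\int|p|^2|\Psi_v|,
\]
the integral being over all the variables. We write $\|\cdot\|_{v_0}$ for the unweighted $L^2$ norm.

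The set of times is $\Omega=\prod_u\{0,\dots,b_u-1\}$. For $s\ne t$ in $\Omega$ let $v(s,t)$ be the last vertex at which they differ, and declare $s<t$ if $s$ has the smaller digit there. Put $v(s,s)=*$, a symbol smaller than all vertices. Then
\begin{equation}\label{ultra}
v(r,t)=\max\{v(r,s),v(s,t)\},\qquad r\le s\le t.
\end{equation}

\subsection{Time-dependent norms}
Let $\delta_0=\delta$ and $\delta_h=\delta+4^{h-J}$ for $1\le h\le J$. Define
\[
A_0=1,\qquad A_h=\frac{A_{h-1}}{(1+\delta_h)^2},\qquad a_h=\frac{\delta_h}{1+\delta_h}A_h .
\]
Note that $A_J\gtrsim(1+\delta)^{-2J}$.

Let $s\in\Omega$, and let $p$ be a linear combination of the monomials $\zeta^r$, $r\in\Omega$. Write $p=p_*+\sum_up_u$, where $p_u$ collects the terms with $v(r,s)=u$. Define the Hilbertian norm
\[
|p|_s^2=a_0\|p_*\|_2^2+\sum_u\Big(A_{d(u)}\|p_u\|_u^2+\sum_{1\le h<d(u)}a_h\|p_u\|_{u_h}^2\Big).
\]
Given in addition a vertex $v$ of depth $d$, put
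\[
\xi_0=p_*,\qquad\xi_h=\sum_{v_h\le u<v_{h+1}}p_u\quad(1\le h<d),\qquad\xi_d=p_v,
\]
and let $\Xi_h=\xi_0+\dots+\xi_h$ and $D_h=\|\Xi_h\|_{v_h}^2$. We will use two observations.
\begin{enumerate}
\item[(a)] The modulus of $\Xi_{h-1}$ does not depend on $\zeta_u$ for $u\ge v_h$. Hence $\|\Xi_{h-1}\|_{v_h}^2=D_{h-1}$.
\item[(b)] If $u>v_h$, then $p_u$ is orthogonal with respect to $\|\cdot\|_{v_h}$ to all $p_{u'}$ with $*\le u'<u$. Indeed, the exponents of $\zeta_u$ differ, and the weight does not involve $\zeta_u$.
\end{enumerate}

\begin{lemma}\label{rec}
For $0\le h\le d$ one has $a_h\|\xi_h\|_{v_h}^2\le|p|_s^2$ and
\[
A_hD_h+\sum_{i=1}^h\frac{\delta_i}{1+\delta_i}A_{i-1}D_{i-1}\le(1+\delta^{-1})|p|_s^2 .
\]
\end{lemma}
\begin{proof}
Put $Y_0=a_0\|p_*\|_2^2$ and, for $h\ge1$,
\[
Y_h=A_h\|p_{v_h}\|_{v_h}^2+a_h\sum_{v_h<u<v_{h+1}}\|p_u\|_{v_h}^2,
\]
the sum being empty for $h=d$. Then $\sum_hY_h\le|p|_s^2$, and the first claim follows from (b). By (a) and (b),
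\[
D_h\le(1+\delta_h)D_{h-1}+(1+\delta_h^{-1})\|p_{v_h}\|_{v_h}^2+\sum_{v_h<u<v_{h+1}}\|p_u\|_{v_h}^2 .
\]
Multiplying by $A_h$, we get
$A_hD_h\le(1+\delta_h)^{-1}A_{h-1}D_{h-1}+(1+\delta^{-1})Y_h$. Also $A_0D_0=(1+\delta^{-1})Y_0$. Adding these relations proves the second claim.
\end{proof}

Let $E_s=\operatorname{span}\{\zeta^r:r\le s\}$ and $E_s'=\operatorname{span}\{\zeta^r:r\ge s\}$, both with the norm $|\cdot|_s$.

\begin{lemma}\label{merge}
If $s<t$, then $|p|_t\le(1+\beta)|p|_s$ for $p\in E_s$, and $|p'|_s\le(1+\beta)|p'|_t$ for $p'\in E_t'$.
\end{lemma}
\begin{proof}
The two claims are symmetric, so we prove the first. Let $v=v(s,t)$ have depth $d$. By \eqref{ultra}, the non-zero components of $p$ relative to $t$ are among $p_u$ for $u>v$, and $\Xi_d$ at the vertex $v$. Thus
\[
|p|_t^2=Y+\sum_{h=1}^d\alpha_h\|\Xi_d\|_{v_h}^2,
\]
where $Y$ is the part of $|p|_s^2$ coming from $u>v$, $\alpha_h=a_h$ for $h<d$, and $\alpha_d=A_d$. By (a) and (b),
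\[
\|\Xi_d\|_{v_h}\le\Big(\sum_{v_h\le u\le v}\|p_u\|_{v_h}^2\Big)^{1/2}+D_{h-1}^{1/2}.
\]
The definition of the norm shows that $Y+\sum_h\alpha_h\sum_{v_h\le u\le v}\|p_u\|_{v_h}^2\le|p|_s^2$. Lemma \ref{rec}, applied with $h=d-1$, gives
\[
\sum_{h=1}^d\alpha_hD_{h-1}\le(1+\delta)^{-2}(1+\delta^{-1})|p|_s^2\le\beta^2|p|_s^2 .
\]
The claim follows from Minkowski's inequality.
\end{proof}

\subsection{The evolution family}
Put $\gamma=\frac19A_J(1+\delta)^{-1/2}$. For $r\le r'$ define
\[
Z(r',r)=\gamma\,\hat\Psi_v(r'-r)\quad\text{if $v=v(r,r')$ is a leaf,}
\]
and $Z(r',r)=0$ otherwise. Let $\Gamma_s$ be the sesquilinear form on $E_s\times E_s'$ with $\Gamma_s(\zeta^r,\zeta^{r'})=Z(r',r)$ if $v(r,s)\ge v(s,r')$, and $0$ otherwise. For $s\le t$ put $B_{t,s}=\Gamma_t-\Gamma_s$ on $E_s\times E_t'$.

\begin{lemma}\label{cross}
One has $|B_{t,s}(p,p')|\le\beta|p|_s|p'|_t$.
\end{lemma}
\begin{proof}
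Let $s<t$, $v=v(s,t)$, and $r\le s<t\le r'$. By \eqref{ultra}, $B_{t,s}(\zeta^r,\zeta^{r'})$ vanishes unless $v(r,s)<v$ and $v(t,r')\le v$. In that case it equals $Z(r',r)$, and $v(r,r')=v$. So we may assume that $v$ is a leaf. Let $\xi_h',\Xi_h'$ be the pieces of $p'$ relative to $t$ and $v$. Then
\[
B_{t,s}(p,p')=\gamma\int\Xi_{J-1}\overline{\Xi_J'}\,\Psi_v
=\gamma\sum_{h=0}^{J-1}\int\xi_h\overline{\Xi_h'}\,\Psi_v+\gamma\sum_{h=1}^J\int\Xi_{h-1}\overline{\xi_h'}\,\Psi_v .
\]
In a term with index $h$, each variable $\zeta_{v_i}$ with $i>h$ enters the polynomial factor only through a fixed monomial. Integrating out these variables gives a factor of modulus at most $\rho_h=\prod_{i>h}n(v_i)^{-1}$. By the Cauchy--Schwarz inequality and Lemma \ref{rec}, such an integral is at most
\[
\rho_h\Big(\frac{1+\delta^{-1}}{A_ha_h}\Big)^{1/2}|p|_s|p'|_t
\le\rho_h(1+\delta_h^{-1})^{1/2}\,\frac{(1+\delta^{-1})^{1/2}}{A_J}|p|_s|p'|_t .
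\]
For $h=0$ we have $\rho_0(1+\delta^{-1})^{1/2}\le1$, by the choice of $n(u)$ at the root. For $h\ge1$ we have $\rho_h\le4^{h-J}$ and $(1+\delta_h^{-1})^{1/2}\le2^{J-h+1}$, so $\sum_{h\ge1}\rho_h(1+\delta_h^{-1})^{1/2}\le4$. The total constant is at most $9\gamma A_J^{-1}(1+\delta^{-1})^{1/2}=\beta$.
\end{proof}

Let $H_s$ be the orthogonal sum of $E_s$ and the space of conjugate-linear functionals on $E_s'$. For $s\le t$ define
\[
U(t,s):H_s\to H_t,\qquad U(t,s)(p,\phi)=\big(p,\ \phi|_{E_t'}+B_{t,s}(p,\cdot)\big).
\]
Since $B_{t,s}=\Gamma_t-\Gamma_s$, we have $U(s,s)=I$ and $U(t',t)U(t,s)=U(t',s)$. By Lemmas \ref{merge} and \ref{cross},
\[
\|U(t,s)\|\le1+2\beta=M .
\]
The vector $x_s=(\zeta^s,0)\in H_s$ and the functional $y_t(p,\phi)=\phi(\zeta^t)$ on $H_t$ have norm $\sqrt{a_0}$, and
\begin{equation}\label{coef}
y_t(U(t,s)x_s)=Z(t,s),\qquad s\le t .
\end{equation}

\begin{proof}[Proof of Proposition \ref{example}]
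For a leaf $v$ put
\[
F_v=\prod_{h=1}^J\Big(\chi_{v_h}\prod_{u\text{ elder sibling of }v_h}(1-q_u)\Big),
\]
and let $F=\sum_vF_v$. For any numbers $q_i\in[0,1]$ one has $\sum_iq_i\prod_{i'<i}(1-q_{i'})\le1$. Using this and $|\chi_u|\le q_u$ inductively, from the leaves up to the root, we get $|F|\le1$.

Each frequency $e$ of $F_v$ satisfies $|e_u|<b_u$ for all $u$, and its last non-zero coordinate is $e_v>0$. It equals $t-s$ for exactly $|\Omega|\prod_u(1-|e_u|/b_u)$ pairs $s,t\in\Omega$, and all these pairs have $s<t$ and $v(s,t)=v$. Moreover, $\hat\Psi_v(e)=0$ unless $e$ vanishes off the path to $v$. Hence Lemma \ref{digit} gives
\begin{equation}\label{pair}
\sum_{s<t}\hat F(t-s)Z(t,s)\ge\gamma|\Omega|\sum_{v\text{ leaf}}\prod_{h=1}^J\Big(1-\frac1{n(v_h)}\Big)^3\gtrsim\gamma|\Omega|\ell .
\end{equation}
Here we used that a vertex with parameter $n$ has fewer than $n$ elder siblings, that $(1-n^{-2})^n\ge1-1/n$, and that $\sum_j1/n_j<\infty$.

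It remains to pass to one variable. Put $N_u=\prod_{u'<u}2b_{u'}$ and $\iota(e)=\sum_ue_uN_u$. If $e\ne0$ and $|e_u|<2b_u$ for all $u$, then $\iota(e)$ has the sign of the last non-zero coordinate of $e$. Consequently $\iota$ embeds $\Omega$ increasingly in $[0,N)$. Likewise $f(z)=F((z^{N_u})_u)$ is an analytic polynomial of degree less than $N$ with $\|f\|_\infty\le1$, and $\hat f(\iota(t)-\iota(s))=\hat F(t-s)$ for $s,t\in\Omega$.

For $0\le i<N$ let $\sigma(i)$ be the largest $s\in\Omega$ with $\iota(s)\le i$. On $\bigoplus_{i=0}^{N-1}H_{\sigma(i)}$, let $T$ map the $i$-th summand to the next one by $U(\sigma(i+1),\sigma(i))$, and the last summand to zero. Then $T^N=0$ and $\|T^n\|\le M$ for all $n$. Place $x_s$ and $y_s$ at position $\iota(s)$, for all $s\in\Omega$. This gives a vector $x$ and a functional $y$ with $\|x\|\|y\|=a_0|\Omega|$. By \eqref{coef}, $y(f(T)x)$ is the left side of \eqref{pair}. Thus
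\[
\|f(T)\|\gtrsim\gamma\ell/a_0\gtrsim(1+\delta^{-1})(1+\delta)^{-2J-1/2}\ell .
\]
Together with \eqref{size} and $J\le\log^*\ell+2$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}(ii)]
Apply Proposition \ref{example} with $\ell$ a small absolute multiple of $\log N$. If $c_3$ is large enough, then $\ell\ge1$ and the resulting order of nilpotency is at most $N$. For $M\ge2$ use $\delta\le16M^{-2}$ and $1+\delta^{-1}\ge M^2/16$. For $M<2$ use $1+\delta\le9(M-1)^{-2}$.
\end{proof}

\subsection{Passage to semigroups}
\begin{proof}[Proof of Theorem \ref{sharp}]
Take $c_2=2c_3+6$. By rescaling time we may assume that $\tau=1$. It suffices to give one example for each of the three terms.

\smallskip
\emph{The term $G_{32}(M,\lambda)$.}
Let $N=\lfloor\lambda/M^2\rfloor$, so that $N\ge\sqrt\lambda\ge M^{c_3}$. Take $T$, acting on $H$, and $f$ from Theorem \ref{poly}(ii). We use a weighted variant of the Bhat--Skeide interpolation \cite{BS}; see also \cite[Section 7.2]{OT}. For $h\in H$ let $\varphi_h:[0,\infty)\to[0,\infty)$ be the piecewise linear function with nodes $\varphi_h(n)=\|T^nh\|^2$. If $n\le x<n+1\le k$ with $n,k$ integers, then
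\[
\varphi_h(k)\le M^2\min\{\varphi_h(n),\varphi_h(n+1)\}\le M^2\varphi_h(x).
\]
It follows that $\varphi_h(x+t)\le M^2\varphi_h(x)$ for $t\ge0$, and that $\varphi_h'\le M^2\varphi_h$ almost everywhere.

On the Hilbert space of functions $\xi:(0,1)\to H$ with $\|\xi\|^2=\int_0^1\varphi_{\xi(r)}(r)\,dr<\infty$, define
\[
(S(t)\xi)(\{r+t\})=T^{\lfloor r+t\rfloor}\xi(r),
\]
where $\{\cdot\}$ is the fractional part. This is a semigroup, and $\|S(t)\xi\|^2=\int_0^1\varphi_{\xi(r)}(r+t)\,dr$. Hence
\[
\|S(t)\|\le\min\{M,e^{M^2t/2}\},\qquad S(N)=0 .
\]
Strong continuity is clear on the dense set of continuous functions with compact support. The operator $S(1)$ acts pointwise by $T$, and testing on functions supported near $0$ gives $\|f(S(1))\|\ge\|f(T)\|$. So $\cT=(S(Nt))_{t\ge0}$ is bounded by $M$ and satisfies
\[
\cC(e_{-\lambda}\cT)=1,\qquad T(1)=0,\qquad\cC(\cT)\gtrsim G_{32}(M,N)\gtrsim G_{32}(M,\lambda).
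\]

\smallskip
\emph{The term $K$.}
The preceding example, with $M=2$ and a sufficiently large parameter in place of $\lambda$, gives a semigroup bounded by $2$ with $T(1)=0$ and $\cC(\cT)\ge K$. By Theorem \ref{main}, it is contractive for an equivalent Hilbertian norm $\|\cdot\|_{\rm eq}$. In each of the norms $((1-\theta)\|h\|^2+\theta\|h\|_{\rm eq}^2)^{1/2}$, $0\le\theta\le1$, it remains bounded by $2$. Its similarity constant depends continuously on $\theta$ and equals $1$ at $\theta=1$. So for some $\theta$ we have $\cC(e_{-\lambda}\cT)\le\cC(\cT)=K$.

\smallskip
\emph{The term $M^2K'$.}
Suppose first that $M\ge8$. Choose a power of two $\mu\in(M/16,M/8]$ and put $n=\mu^2$. Let $(\varepsilon_j)_{0\le j<2n}$ be the Rudin--Shapiro sequence of length $n$ followed by its negative. On $\CC^{2n}$ put $U(t)=\operatorname{diag}(e^{2\pi ijt})$ and $\Delta=\operatorname{diag}(\varepsilon_j)$. The unit vectors $w=(2n)^{-1/2}(1,\dots,1)$ and $w'=\Delta w$ are orthogonal, and $|\langle U(t)w,w'\rangle|\le\sqrt2/\mu$.

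Let $R$ multiply $w$ by $\mu$, multiply $w'$ by $1/\mu$, and fix their orthogonal complement. Then $R-(\mu-1)P_w$ and $R^{-1}-(\mu-1)P_{w'}$ are contractions, where $P_w,P_{w'}$ are the orthogonal projections onto $\CC w,\CC w'$. Hence $\widetilde U(t)=R^{-1}U(t)R$ and $\widetilde\Delta=R^{-1}\Delta R$ satisfy
\[
\|\widetilde U(t)\|\le4\mu\le M/2,\qquad\widetilde\Delta w=\mu^2w' .
\]
The generator of $\widetilde U$ has norm at most $4\pi\mu^4\le M^4/2$. If $M<8$, take instead $\widetilde U(t)=\widetilde\Delta=1$ on $\CC$. In both cases $\|\widetilde\Delta\|\gtrsim M^2$.

Now set
\[
O(t)=\begin{pmatrix}\cos t&K'\sin t\\-(\sin t)/K'&\cos t\end{pmatrix},\qquad
T(t)=\widetilde U(t)\otimes O\Big(\frac t{2K'}\Big).
\]
The generator of $O$ has norm $K'$. Thus $\|T(t)\|\le M$ for $t\le1$, and $\|T(t)\|\le e^{M^4t}\le e^{\lambda t}$ for all $t\ge0$. Since $\widetilde U(1)=I$, we also have $C(T(1))\le K'$.

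The generator of $\cT$ has distinct purely imaginary eigenvalues. So its eigenvectors are orthogonal in any Hilbertian norm making $\cT$ contractive. The operator $\widetilde\Delta\otimes O(\pi/2)$ is diagonal in this basis with unimodular entries, and so is an isometry in any such norm. Therefore
\[
\cC(\cT)\ge\|\widetilde\Delta\otimes O(\pi/2)\|\gtrsim M^2K'.\qedhere
\]
\end{proof}

\section{Final remarks}

\subsection{The range of parameters}
Theorem \ref{main} holds for all $\lambda,\tau>0$. Theorem \ref{sharp}, however, needs some lower bound on $\lambda\tau$ in terms of $M$. For instance, if $K=1$ and $\lambda\tau\le1$, then $\|T(t)\|\le e$ on $[0,\tau]$, and Theorem \ref{main} gives $\cC(\cT)\lesssim K'$ however large $M$ is. We have not determined the optimal bound for $\lambda\tau<M^{c_2}$.

\subsection{The constant in the exponent}
We do not determine the best constant $c$ in $G_c$. It affects the order of magnitude only when $\log^*(\lambda\tau)$ is large compared with $M^2$. For fixed $M\in(1,2)$, Theorem \ref{poly}(ii) and the interpolation used above show that the extremal growth is still $\log(\lambda\tau)\exp(-\Theta(\log^*(\lambda\tau)))$, with constants depending on $M$. We do not know the sharp dependence as $M\to1$.

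\end{document}
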